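\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\def\A{\mathcal{A}}
\def\Neighb{\mathcal{N}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{theo}[defi]{Theorem}

\begin{document}

\title{{\bf One-dimensional cellular automata\\ with several stable constant
configurations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let us consider a cellular automaton whose cells make errors with a small
probability. A constant configuration is stable if, starting from it, the
other letters remain rare forever. In dimension two, both constant
configurations are stable for Toom's rule. On the line, G\'acs showed that
information can survive noise, but his automata keep it inside a permanent
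hierarchical computation. We construct, on the alphabet $\{0,1\}$ and on any
other finite alphabet, a one-dimensional cellular automaton for which every
constant configuration is stable. Each probabilistic cellular automaton (PCA)
within distance $\varepsilon$ of this rule has, for each letter, an invariant
measure in which the other letters have density $O(\varepsilon)$. The
error-correcting hierarchy is created around the errors and disappears once
they are repaired. The proof is self-contained.
\end{abstract}

\tableofcontents

\section{Introduction}

Take a line of cells, each holding a letter of a finite alphabet, and update
all of them simultaneously by the same local rule. One speaks of a cellular
automaton (CA) if the rule is deterministic, and of a probabilistic cellular
automaton (PCA) if it is random. The central question of the theory
\cite{toombook} is whether a PCA with positive rates can remember something
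about its initial configuration, and in which way.

\medskip

A Bernoulli invariant measure of full support leaves no room for memory. For
the positive-rates PCA whose space-time diagrams are studied by Mairesse and
Marcovici \cite{MM}, ergodicity goes back to Vasilyev \cite{vas}, and the
general case is due to Marcovici and Taati \cite{MT}. The degenerate Bernoulli
measures, that is, the Dirac masses on the constant configurations, behave
differently. On $\Z^2$, every small perturbation of Toom's majority rule has an
invariant measure close to ``all $0$'' and another one close to ``all $1$''
\cite{toom80}. One says that both configurations are \emph{stable}.

Is there such a rule on $\Z$? It cannot be monotone for a total order on the
alphabet \cite{toom80,GT}. In 1978, G\'acs, Kurdyumov and Levin \cite{GKL}
found a binary rule which erases the finite islands of both letters, but it is
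not stable under strongly biased noise \cite{park}; see \cite{gacs23,BFMM} for
accounts. G\'acs \cite{gacs86,gacs01} then disproved the positive rates
conjecture by other means. In his automata, a bit is kept in one field of the
state, while the other fields run an infinite hierarchy of simulations at all
places and at all times. The self-organizing version can be started from a
constant configuration, but it builds the hierarchy and does not stay close to
that configuration. To our knowledge, no one-dimensional CA with two stable
constant configurations was known, on any alphabet. Our goal is to construct
one, on every alphabet (Theorem \ref{th-main}).

\medskip

There are three steps. First, we define a hierarchy of simulations with no
blocks, no addresses and no clock. Each level consists of sparse points of
space-time, which exist only where they have something to carry. Nothing has
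to be aligned, and the empty diagram is a legal one. Second, we show that each
level simulates the next one in spite of isolated errors, with a loss of speed
which is summable over the levels. Third, we show that a persistent island
raises alarms at higher and higher levels, until one of them is large enough
to look on both sides of the island and paint over it.

Several ingredients are borrowed. Self-simulation and the decomposition of the
errors into sparse clusters are due to Kurdyumov \cite{kurd} and G\'acs
\cite{gacs86,gacs01}. Programs which receive their level as an input are used
as in \cite{DRS}. Triple redundancy goes back to von Neumann \cite{vN}, and
tracing a wrong letter back through left and right predecessors is an idea of
Toom \cite{toom80}. No theorem from these papers is needed.

\medskip

Section 2 contains the definitions and the main result. The automaton is built
in Section 3. The simulation is analyzed in Section 4, and the islands in
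Section 5. Consequences for PCA are drawn in Section 6.

\medskip

{\bf Notations.} A point of the plane is written $z=(x(z),t(z))$, and
$e=(0,1)$. Distances $|z-\tilde z|$ and $d(z,U)$, and closed balls
$B(z,\rho)$, refer to the maximum norm. A set is \emph{$\rho$-separated} if its
points are at mutual distance larger than $\rho$. We write $\tilde z\succ z$ if
$x(\tilde z)>x(z)$, or if $x(\tilde z)=x(z)$ and $t(\tilde z)>t(z)$.

\section{Probabilistic cellular automata and stable configurations}

\subsection{Definitions and main result}

Let $\A=\{0,\dots,n\}$, with $n\geq 1$. A PCA is given by a finite neighborhood
$\Neighb\subset\Z$ and a function $f$ from $\A^{\Neighb}$ to the probability
measures on $\A$. From a configuration $x\in\A^\Z$, the cells draw their new
letters independently, cell $i$ using the law $f((x_{i+v})_{v\in\Neighb})$. The
PCA has \emph{positive rates} if all these laws have full support. If they are
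all Dirac masses, it is a CA, which we view as a map $\Phi:\A^\Z\to\A^\Z$.

\begin{defi}[Toom \cite{toom80}]
Let $\Phi$ be a CA which fixes the constant configuration $\omega^\Z$. Let
$X=(X_i^t)_{i,t\in\Z}$ be a space-time diagram equal to $\omega$ for $t<0$. Its
set of \emph{errors} is
\[
E=\{(i,t)\mid X_i^t\neq\Phi(X^{t-1})_i\}.
\]
A random such diagram is an \emph{$\varepsilon$-perturbation} of $\omega^\Z$ if
$\P(U\subset E)\leq\varepsilon^{|U|}$ for every finite set $U$. The
configuration $\omega^\Z$ is \emph{stable} if $\P(X_i^t\neq\omega)$ tends to
$0$ with $\varepsilon$, uniformly in $(i,t)$ and in the perturbation.
\end{defi}

Observe that the letters written by the errors are arbitrary, and that errors
at time $0$ amount to a perturbed initial configuration.

\begin{theo}\label{th-main}
For every finite alphabet $\A$, there exist a CA $\Phi$ on $\A^\Z$ which fixes
the constant configurations, and a constant $C$, such that for every
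$\omega\in\A$ and every $\varepsilon$-perturbation $X$ of $\omega^\Z$,
\[
\forall i,t\in\Z,\qquad \P(X_i^t\neq\omega)\leq C\varepsilon .
\]
In particular, all the constant configurations are stable. Moreover, a
configuration equal to $\omega$ outside an interval of length $N$ is mapped to
$\omega^\Z$ in at most $N^{1+o(1)}$ steps of $\Phi$.
\end{theo}

\subsection{Scales and clusters of errors}

Fix a large integer $k_0$. It is convenient to place the cells on
$2^{-k_0}\Z$, so that space-time is $\Lambda=2^{-k_0}\Z\times\Z$. For
$k\geq k_0$, set
\[
L_k=2^{k^2-k_0^2},\qquad \ell_k=k^{10}L_k,\qquad r_k=k^{-30}L_k .
\]
When $k$ is fixed, we drop the index, and a prime always refers to level $k+1$.
The constants in $O(\cdot)$ depend neither on $k$ nor on $k_0$, and all
inequalities are meant for $k_0$ large enough. Since $L'=2^{2k+1}L$, any length
$k^{O(1)}2^k\ell$ is much smaller than $r'$.

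Set $E_{k_0}=E_{k_0+1}=E$ and, for $k>k_0$,
\[
E_{k+1}=\{z\in E_k\mid \exists\tilde z\in E_k,\ L_k<|z-\tilde z|\leq
k^{20}\ell_k\}.
\]
Thus, for all $k\geq k_0$,
\begin{equation}\label{eq-cluster}
f\in E_k\setminus E_{k+1}\quad\Longrightarrow\quad
E_k\cap B(f,k^{20}\ell_k)\subset B(f,L_k).
\end{equation}

\begin{lemm}\label{le-sparse}
There is a constant $C_0$, depending on $k_0$, such that every
$\varepsilon$-perturbation satisfies
$\P(z\in E_{k_0+1+j})\leq(C_0\varepsilon)^{2^j}$ for all $z$ and $j\geq0$.
\end{lemm}

\begin{proof}
Set $k=k_0+1+j$. Unfolding the definition, a point of $E_k$ is the root of a
binary tree with $2^j$ leaves in $E$, all within distance
$\sum_{i<k}i^{20}\ell_i<L_k/2$. By induction, these leaves are distinct. The
number $N_j$ of possible trees with a given root satisfies $N_0=1$ and
$N_{j+1}\leq 2^{O(k^2)}N_j^2$, so that $N_j\leq C_0^{2^j}$. We conclude by a
union bound.
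\end{proof}

The rest of the proof is deterministic. We shall establish the following.

\begin{prop}\label{pr-main}
There is a CA $\Phi$, fixing the constant configurations, with the following
property. For every $\omega$, every diagram $X$ equal to $\omega$ at negative
times, and every $z$ with $X(z)\neq\omega$, there exists $k\geq k_0$ such that
$d(z,E_k)\leq\ell_{k+2}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th-main}]
A ball of radius $\ell_{k+2}$ contains $2^{O(k^2)}$ points of $\Lambda$.
Summing the bounds of Lemma \ref{le-sparse} gives $C\varepsilon$ for small
$\varepsilon$, hence for all $\varepsilon$ after increasing $C$. An island of
length $N$ is produced by errors at time $0$. If $k>k_0$ is the first index
with $L_k\geq N$, then $E_{k+1}=\emptyset$. So $X=\omega$ after time
$\ell_{k+2}=N^{1+o(1)}$.
\end{proof}

\section{Construction of the automaton}

A \emph{diagram of level $k$} consists of three subsets of $\Lambda$, whose
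points are called \emph{events}. The three \emph{kinds} of events are the
\emph{carriers}, each with a message of $\beta_k$ bits, the \emph{alarms}, and
the \emph{samples}, each with a letter. Alarms and samples are inputs, supplied
by the level below. Carriers obey a local rule, which we now define. In words,
their only task is to store the values of some circuits drawn in space-time.
These circuits repair islands, and compute the diagram of level $k+1$.

\subsection{Carriers and tokens}

The \emph{window} of level $k$ is
\[
W=\{(x,t)\mid \ell\leq t\leq5\ell,\ |x|\leq(1+1/k)\,t\}.
\]
Let $G$, resp. $S$, be the set of the $g\in L\Z^2$ such that $B(g,5L)$, resp.
$B(g,10L)$, is included in $W$.

\paragraph{Accepted points.} An alarm is \emph{isolated} if there is no other
alarm within distance $r$. A \emph{source} is a carrier or an isolated alarm. A
\emph{class} is a pair (kind of source, $g$) with $g\in G$. There are at most
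$100k^{20}$ classes, and we order them lexicographically. A point $z$ is a
\emph{candidate} of this class if $z-g$ is a source of this kind. It is
\emph{accepted} if it is a candidate of some class $j$, and no other point of
$B(z,r)$ is a candidate of a class $\leq j$.

\paragraph{Tokens.} A \emph{type} is a finite acyclic circuit whose nodes have
positions in $L\Z^2$. One node is the root. Any other node has at least one
parent, and its position is obtained from that of each parent by adding an
element of $S$. A \emph{job} is a type together with an \emph{anchor}
$Z\in\Lambda$. A \emph{token} consists of a job, a node and a value; it sits at
the position of the node, translated by $Z$.

The types are listed in Section \ref{ss-jobs}. They are either \emph{small} or
\emph{large}, and the nodes of a large type are divided into two phases. Two
tokens are \emph{rivals} if they have the same type and phase, sit within
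distance $L$, and have distinct anchors within distance $r$ (small types) or
$r'$ (large types).

The message of a carrier $z$ describes, in relative coordinates, a list of
tokens sitting in $B(z,L)$, and possibly a \emph{deadline} in $(t(z),t(z)+L']$.
An ill-formed message is read as empty. The tokens \emph{present} at a point
$y$ are those listed at $y$ by the $\succ$-largest carrier of $B(y,L)$; there
are none if there is no such carrier. A node sitting at $y$ \emph{sees} the
tokens, isolated alarms, samples and carriers with a deadline that are in
$B(y-2\ell e,L)$.

\paragraph{Token rule.} A root is \emph{proposed} if what it sees satisfies the
starting condition of its type; the job is then said to be \emph{started}. This
condition always requires seeing a token or an isolated alarm. Any other node
is proposed if the tokens of all its parents, in the same job, are present. The
value is a function, given by the type, of the values of the parents and of
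what the node sees. The rule prescribes at $y$ the proposed tokens which have
no proposed rival with a $\succ$-larger anchor.

\paragraph{Carrier rule.} An accepted point $z$ lists the tokens prescribed by
the token rule in $B(z,L)$. If one of them is a \emph{pulse} (defined below),
it takes the deadline $t(z)+L'$. Otherwise, it takes the latest deadline of the
carriers of $z-W$, provided that it is larger than $t(z)$. The rule prescribes
a carrier at $z$, with this message, if and only if $z$ is accepted and has a
token or a deadline.

\medskip

By the choice of $G$ and $S$, what the carrier rule prescribes at $z$ depends
only on the events of $z-W$. We say that a diagram is \emph{correct} at a point
if it obeys both rules there.

\begin{lemm}\label{le-net}
The accepted points are $r$-separated. If the carrier rule holds on
$B(y,7\ell)$, then every candidate of $B(y,L)$ is within $L/10$ of an accepted
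point, and the token rule holds at $y$.
\end{lemm}

\begin{proof}
If two points within distance $r$ were accepted with classes $i\leq j$, the
first would block the second. So the sources of each kind are $r$-separated in
$B(y,7\ell)$. Near $y$, a candidate which is not accepted is therefore within
$r$ of a candidate of a strictly smaller class. Iterating, we reach an accepted
point within $100k^{20}r\leq L/10$.

The carriers of $B(y,L)$ list the prescribed tokens. It remains to see that
there is such a carrier when a token is prescribed at $y$. In that case, there
is a source $z$ within $2L$ of $y-s$, for some $s\in S$. The point of $L\Z^2$
nearest to $y-z$ belongs to $G$. So there is a candidate within $L/2$ of $y$,
hence an accepted point in $B(y,L)$, and its list is not empty.
\end{proof}

\subsection{The jobs}\label{ss-jobs}

A vector $(x,t)\in L\Z^2$ with $t\geq2\ell$ and
\begin{equation}\label{eq-speed}
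|x|\leq(1+1/k-k^{-5})\,t
\end{equation}
is a sum of elements of $S$: cut it into equal pieces of duration between
$2\ell$ and $4\ell$, and round the division points. So a value can be copied
along it by a \emph{wire}, which stays within $L$ of the segment. In the same
way, a tree can copy a value to all the lattice points of a region, or collect
values from them.

A \emph{probe} at $y$ consists of a node at $y$, joined by a wire to a node at
$y+5\ell e$. The latter returns the letter $c$ if it sees at least one sample
and all the samples it sees have the letter $c$. Otherwise it returns nothing.

Some tokens are \emph{paint tokens}. They hold a letter, and are either
\emph{native} or \emph{relayed}. The \emph{order} of a carrier is the least
letter of the relayed paint tokens in its list if there are any, and otherwise
the least letter of the native ones. A carrier which lists no paint token has
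no order.

\paragraph{Small jobs.} Every isolated alarm $z$ starts two jobs, with anchor
$z$ and root at $z+2\ell e$.

\begin{itemize}
\item The \emph{painter} probes at the two points $z+(\pm2k\ell,4k\ell)$. If
both probes return the same letter, it puts native paint tokens with this
letter on all its lattice points in the rectangle
$z+[-k\ell,k\ell]\times[10k\ell,11k\ell]$.

\item The \emph{detector} looks for an isolated alarm in
\begin{equation}\label{eq-cone}
z+\{(x,t)\mid k^3\ell\leq t\leq k^{14}\ell,\ |x|\leq t/2\},
\end{equation}
and collects the answer at $z+k^{15}\ell e$. If the answer is positive, this
last token is a \emph{trigger}. A trigger which sees no carrier with a deadline
is a \emph{pulse}.
\end{itemize}

\paragraph{Large jobs.} The first phase of a large job is its \emph{filter}. It
lies within $O(r')$ of the root, and contains all the lattice points of a
square of side $3r'$. Its last node descends from all the others and receives
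the value of the root. The job \emph{passes} if this last token is present. All
the nodes of the second phase descend from it.

Each event $Z$ of level $k+1$ has three copies, at $Z+au$ for the
\emph{indices} $a\in\{-1,0,1\}$, where $u=(k^6L',0)$. A copy is held in an
\emph{output row} of $\beta'$ consecutive nodes beginning at $Z+au$. Each of
them holds a flag, which tells whether there is an event, and one bit of its
content.

An output row is always followed by a \emph{broadcast}. For every
$g\in L'\Z^2$ within $L'$ of $W'$ and every index $b$, parallel wires bring the
row to $Z+g+bu-20L'e$. Their slope is at most $1+1/(k+1)+O(k^{-4})$, so that
\eqref{eq-speed} holds. Two copies of the row then sweep left and right at
speed $1/2$. They leave in the $i$-th column the flag and the bit number
$i\bmod\beta'$, which are copied upwards. This fills the square
$B(Z+g+bu,3L')$, which we call a \emph{display}.

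Consider a job of anchor $Z$ and index $b$, at a node within $2L'$ of $Z+bu$.
Its \emph{view} of a point $Z^*\in Z-W'$, for a given kind of event, is defined
as follows. Let $g$ be the point of $L'\Z^2$ nearest to $Z-Z^*$ (ties are
broken by $\succ$). For each $a$, read the display $(g,b)$ of a job of this
kind with anchor $Z^*$ and index $a$. Use the first type whose display is
flagged, and the null word if there is none. Then take the bitwise majority of
the three words. One node suffices to get the flag, and $2\beta'$ consecutive
nodes get the whole word.

There are four families of large types. The anchor is denoted by $Z$.

\begin{itemize}
\item \emph{Update jobs}, which produce the carriers of level $k+1$. There is
one type for each class (kind, $g$) of level $k+1$ and each index $b$. The root
is at $Z+bu-L'e$. The job is started if its view has an event of this kind at
$Z-g$. The second phase begins with $2^k$ rows of $2^k$ nodes, which run a
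universal Turing machine, one step per row, each node holding a block of the
tape. In the first row, $2\beta'$ consecutive nodes record the display tokens
that they see, and the next ones hold a program. This program applies the
carrier rule of level $k+1$, at the point $Z$, to the view of $Z-W'$. The
result goes to the output row, whose first node also receives the order of the
resulting carrier.

\item \emph{Service jobs.} The root is at $Z+2\ell e$. The job is started by a
flagged output row of an update job with anchor $Z$ and index $0$, and it reads
the order. If there is one, the job puts relayed paint tokens with this letter
on all its lattice points in $B(Z+\ell'e,3L')$. In any case, it probes at the
three points $Z+\ell'e+(ik^3\ell,0)$, $i\in\{-1,0,1\}$. If two probes return
the same letter, it starts a sample courier with this letter and anchor
$Z+3\ell'e$.

\item \emph{Couriers}, one type for samples and one for alarms. The root is at
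$Z-\ell'e$. An alarm courier is started by a pulse sitting at
$Z-\ell'e-2\ell e$. A courier sends three wires, which start the three
transmitters of the same kind and anchor, and give them its letter, if any.

\item \emph{Transmitters}, one type for each of these two kinds and each index
$a$. The root is at $Z+au-L'e$. The job writes the alarm or the sample in its
output row.
\end{itemize}

The following property of the large types is used repeatedly:
\begin{equation}\label{eq-star}
\parbox{0.82\textwidth}{the ancestors of a node lie within $O(L')$ of the
segment which joins the root to this node.}
\end{equation}

\subsection{Closing the recursion}

The rule of level $k$ refers to the rule of level $k+1$, and the length of the
messages has not been fixed yet.

\begin{lemm}
There is an integer $D$ such that, for $\beta_k=k^D$ and $k_0$ large enough,
the above description can be realized simultaneously for all $k\geq k_0$.
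\end{lemm}

\begin{proof}
There are $k^{O(1)}$ types, each with $k^{O(1)}$ nodes per position. A small
job has diameter $k^{O(1)}r$, and a large one $k^{O(1)}r'$. Two prescribed
tokens are never rivals. So, whatever the diagram, at most $k^{O(1)}$ tokens
are prescribed in a ball of radius $L$. The job and the node of a token take
$O(k^2)$ bits in relative coordinates. The only values of unbounded length are
the blocks of tape. They have to contain the display tokens of a ball of radius
$L$. We give them the length $k^{O(1)}$ which suffices when the token rule
holds in that ball, and truncate otherwise. None of these exponents depends on
$\beta'$. So the prescribed messages fit in $k^D$ bits, for some fixed $D$.

Let $\Psi(p,k_0,k,\cdot)$ be the algorithm which evaluates the carrier rule of
level $k$ on a list of events, when the update jobs run the program $p$ on the
input $(p,k_0,k+1,\text{view})$. The circuits are made of polynomially many
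wires, trees and arrays with explicit coordinates. The proposed tokens are
found among the children of the listed tokens and the roots that these tokens
or the alarms can start. To evaluate a token, $\Psi$ performs at most one step
of the universal machine. So $\Psi$ runs in time polynomial in $k$, in the
length of $p$, and in the length of the list. Take for $p$ the code of $\Psi$.
A view has size $k^{O(1)}$, so the computation of an update job takes
$k^{O(1)}\leq2^k$ steps and tape cells.
\end{proof}

\subsection{The cellular automaton}

In this section $k=k_0$, so that $L=1$. A configuration stores a background and
the recent events of level $k_0$. Since there is no alignment, we use
superposed patterns with small overlaps, as in optical orthogonal codes
\cite{CSW}.

\paragraph{Writing and reading.} A \emph{label} consists of a kind, an age in
$\{0,\dots,5\ell\}$, a bit number, and a bit value. There are $\nu=k^{O(1)}$
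labels. Choose greedily a set of $10\nu^2$ integers of size $k^{O(1)}$ whose
nonzero differences are all distinct. Split it into sets $P_q$ of size $10\nu$,
one for each label $q$. To write an event located at cell $i$, we \emph{mark}
the cells of $i+P_q$, for each label $q$ describing one of its bits. A marked
cell holds the letter of the background plus one, modulo $n+1$. Any other cell
holds the letter of the background.

A \emph{spike} is a cell whose letter differs from those of its two neighbors.
The pair $(i,q)$ is read if $i+P_q$ contains more than $5\nu$ spikes. An event
is read if exactly one value is read for each of its bits. The \emph{color} of
a cell is the largest letter which fills more than half of some block of
$2^{\lfloor k/2\rfloor}$ consecutive cells containing it, and $0$ if there is
no such letter.

\paragraph{The map $\Phi$.} It performs the following operations.
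\begin{enumerate}
\item Read the colors and the events. Increase the ages by one, and forget the
events which are too old.
\item Add events of age $0$: the carriers prescribed by the carrier rule; an
alarm at $x$ if the color is constant on $(x,x+1]$ and different at $x$; and,
at the location of each carrier of age $3\ell$, a sample with the color of that
cell.
\item Delete the events which are within $r$ of another event of the same kind
and age.
\item The background at $x$ is the least order of the carriers located within
$3$ of $x$ whose age is within $3$ of $\ell$. If there is no such order, it is
the color at $x$.
\item Write the events on this background.
\end{enumerate}
These operations are local and commute with the shift, so that $\Phi$ is a CA.
It fixes the constant configurations.

\begin{lemm}\label{le-code}
The events read in an image of $\Phi$ are exactly those that were written. If
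the background is constant within distance $2^{-k/2}$ of a cell, then it is the
color of this cell.
\end{lemm}

\begin{proof}
Consider a stretch of $k^{O(1)}$ cells. It is shorter than $r$, so by step 3,
each label is written at most once there. For $c\geq1$, the cells of color at
least $c$ form a union of blocks. So the background changes $O(1)$ times in the
stretch, and at most $\nu$ cells are adjacent to a change. Two patterns $i+P_q$
with distinct pairs $(i,q)$ share at most one cell. So a pattern which is not
written contains at most $\nu$ marks.

If $(i,q)$ is written, then $(i\pm1,q)$ are not, and $i+P_q$ contains at least
$7\nu$ spikes. Suppose that $(i,q)$ is not written. Away from the changes of
background, a spike is marked or has two marked neighbors. Since one of the
pairs $(i\pm1,q)$ is not written, $i+P_q$ contains at most $3\nu$ spikes.
Finally, a block has length at most $2^{-k/2}<r$, so it contains only
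$k^{O(1)}$ marks. This gives the second claim.
\end{proof}

\section{Each level simulates the next one}

From now on, we fix $\omega$ and a diagram $X$ equal to $\omega$ at negative
times. Let us associate to $X$ a diagram $\xi_k$ of each level. The events of
$\xi_{k_0}$ at time $t$ are the events of age $0$ read in $X^t$. Suppose that
$\xi_k$ is defined. For each point $Z$, kind, and index $a$, read the first
corresponding output row whose tokens are all present and flagged, or the null
word if there is none. The bitwise majority of these three words defines
$\xi_{k+1}$ at $Z$. By induction,
\begin{equation}\label{eq-past}
\xi_k\text{ has no event before time }-L_k .
\end{equation}

\begin{prop}\label{pr-sim}
For all $k\geq k_0$, the following holds.
\begin{itemize}
\item[(i)] If $d(z,E_{k+1})>25\ell_k$, then $\xi_k$ is correct at $z$.
\item[(ii)] Assume that $d(Z,E_{k+1})>25\ell_{k+1}$. The views of the update
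jobs of anchor $Z$ coincide with $\xi_{k+1}$. The point $Z$ is a carrier of
$\xi_{k+1}$ if and only if the service job of anchor $Z$ passes, and this job
has the order of $Z$. It is an alarm, or a sample, if and only if the
corresponding courier passes, and the letter is the same.
\item[(iii)] The alarms of $\xi_k$ at distance more than $26\ell_k$ from $E_k$
are isolated.
\end{itemize}
\end{prop}

In words, the rules of level $k$ tolerate the errors of $E_k\setminus E_{k+1}$,
although its exchanges with the level below do not. The proof rests on a
preliminary lemma.

\begin{lemm}\label{le-jobs}
There is an absolute constant $C_1$ with the following properties.
\begin{itemize}
\item[(a)] Let $\xi_k$ be correct on $B(z,3k^{15}\ell)$. The tokens of a small
job of anchor $z$ are all present if $z$ is an isolated alarm, and none is
present otherwise.
\item[(b)] Let $\xi_k$ be correct within $C_1L'$ of the root of a large job. If
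this job passes, no other job of its type with anchor within $r'$ does. It
passes if it is started and no such job with a $\succ$-larger anchor is
started.
\item[(c)] Let $\xi_k$ be correct within $C_1L'$ of the segment joining the
root of a large job to a node of its second phase. The token of this node is
present if and only if the job passes. Its value is then the one computed by
the circuit.
\end{itemize}
\end{lemm}

\begin{proof}
Where the token rule holds, all the ancestors of a proposed token are present.
In (a), a proposed rival would therefore come from another alarm within $r$.
The second claim of (b) is proved in the same way. For the first one, the
squares of the two filters overlap, so two of their tokens are rivals and
cannot both be present.

In (c), suppose that the job passes, and consider a proposed rival of our token
or of one of its ancestors in the second phase. By \eqref{eq-star}, the
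ancestors of this rival lie in the region where $\xi_k$ is correct. So its job
passes too, which contradicts (b). We conclude by induction along the circuit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr-sim}]
We prove by induction that the carrier rule of level $k$ holds at distance more
than $15\ell_k$ from $E_{k+1}$. This gives (i) by Lemma \ref{le-net}. For
$k=k_0$, it follows from Lemma \ref{le-code}, since step 3 deletes nothing away
from the errors. Property (iii) is clear for $k=k_0$.

Let $d(Z,E_{k+2})>15\ell'$. By \eqref{eq-cluster} and the induction hypothesis,
there is a point $f$ such that $\xi_k$ is correct on
$B(Z,14\ell')\setminus B(f,2L')$. Say that a segment is \emph{hit} if it passes
within $C_2L'$ of $f$, where $C_2$ is an absolute constant much larger than
$C_1$. Say that a copy $Z^*+au$ is \emph{close} if it is within $k^5L'$ of $f$.
By Lemma \ref{le-jobs}(c), if the segment $[Z^*+au,Z+bu]$ is not hit, then what
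is read at its end is the content of the output rows at its origin, whether or
not there is an event. We make two observations on a copy $Z^*+au$ which is not
close.

\medskip

\emph{If its views coincide with $\xi_{k+1}$, then its update jobs output what
the carrier rule prescribes at $Z^*$.} Indeed, each of these jobs which passes
outputs this value. If a carrier is prescribed, then $Z^*$ is accepted with
some class. The job of this class is started, and no other job of its type is
started within $r'$, by the definitions of acceptance and isolation. So it
passes.

\emph{If the segment $[Z^*-\ell'e,Z^*+au]$ is not hit, then each of its
transmitters produces an output if and only if the corresponding courier of
anchor $Z^*$ passes, and with the same letter.} Indeed, the transmitters near
this copy are started exactly by the couriers which pass, and the anchors of
those are $r'$-separated.

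\medskip

Now let $Z+bu$ be a copy which is not close, and let $Z^*\in Z-W'$. Let us show
that its view of $Z^*$ coincides with $\xi_{k+1}$. This is clear if none of the
three segments $[Z^*+au,Z+bu]$ is hit. These segments have a common end, and
their slopes are bounded by $2$ and differ by at least $k^{-4}/6$. If two of
them were hit, $f$ would be within $O(k^4L')$ of this end, which is excluded.
So assume that exactly one is hit, the one of index $a_0$. Then
$t(f)\geq t(Z^*)-C_2L'$.

Let $a\neq a_0$. The copy $Z^*+au$ is at distance at least $k^6L'/3$ from the
segment of index $a_0$, so it is not close. The segments arriving at this copy
lie before time $t(Z^*)$ and have slope at most $2$. If one of them were hit,
$f$ would be within $O(L')$ of the copy. So none is hit. By the two
observations, the two copies of index $a\neq a_0$ have the same outputs. These
outputs are read faithfully at $Z+bu$, and they determine the majority both in
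the view and in $\xi_{k+1}$.

At least two copies of $Z$ are not close. By the first observation, they output
the prescribed value. So the carrier rule of level $k+1$ holds at $Z$.

Under the assumption of (ii), the same argument applies at all the points
within $r'$ of $Z$, with no segment hit and no close copy. The three copies
then agree with $\xi_{k+1}$. The service jobs which are started pass, since the
carriers are $r'$-separated. Finally, (iii) at level $k+1$ follows from (ii)
and Lemma \ref{le-jobs}(b).
\end{proof}

The deadlines are used only through the next lemma.

\begin{lemm}\label{le-pulse}
Let $\xi_k$ be correct on $B(y,3L')$. If there is a trigger or a carrier with a
deadline at $y$, there is a pulse in $B(y,2L')$. If there is a pulse at $y$,
there is none in $y+\{(x,t)\mid L'/4\leq t\leq L'/2,\ |x|\leq t/3\}$.
\end{lemm}

\begin{proof}
A trigger which is not a pulse sees a deadline. A deadline can be traced back,
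from window to window and for a time at most $L'$, to a carrier listing a
pulse. This gives the first claim.

For the second one, let $\tilde y$ be in the given set. Cut the segment from
$y$ to $\tilde y-2\ell e$ into pieces of duration between $2\ell$ and $4\ell$.
Each division point is within $L$ of a carrier whose deadline is at least
$t(y)+L'-L$. Indeed, this holds for $y$. Such a carrier has a candidate within
$L/2$ of the next division point, and the accepted point given by Lemma
\ref{le-net} inherits a deadline at least as large. So a trigger at $\tilde y$
sees a deadline.
\end{proof}

\section{Erosion of the islands}

We call the letter $\omega$ \emph{white}, and the other letters \emph{black}.
Let $K_{k_0}$ be the set of the points $(x,t)$ such that the color of $x$ in
$X^t$ is black, and set
\[
K_{k+1}=\{z\in K_k\mid d(z,E_k)>k^2\ell_k\}.
\]
In words, $K_k$ consists of the black points which are not accounted for by a
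nearby cluster of lower level. We shall prove that $\bigcap_kK_k=\emptyset$.

Whenever we consider jobs of level $k$ below, they are at distance more than
$L'/2$ from $E_{k+1}$. So Proposition \ref{pr-sim}(i) applies, and we use it
without further mention.

\subsection{Probing and painting}

\begin{lemm}\label{le-quiet}
Assume that $B(z,40\ell_k)$ does not meet $K_k\cup E_k$. Then, in $\xi_k$,
there is no alarm at $z$, a sample at $z$ is white, and a carrier at $z$ is
followed by a sample at $z+3\ell_ke$. Consequently:
\begin{itemize}
\item[(a)] where $\xi_k$ is correct, a probe at $y$ returns white unless
$d(y,K_k\cup E_k)\leq50\ell_k$;
\item[(b)] a trigger of level $k$ at distance more than $L_{k+1}$ from
$E_{k+1}$ is within $2k^{15}\ell_k$ of $K_{k+1}$.
\end{itemize}
\end{lemm}

\begin{proof}
By \eqref{eq-cluster} and the definition of $K_{k+1}$,
\begin{equation}\label{eq-two}
\parbox{0.82\textwidth}{if the distance between two points of $K_k\cup E_k$ is
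in $[k^3\ell/2,k^{19}\ell]$, then one of them is within $k^2\ell$ of
$K_{k+1}\cup E_{k+1}$.}
\end{equation}
The first claim is clear for $k=k_0$. Assume it at level $k$. The token of a
probe at $y$ is listed by a carrier of $B(y,L)$, and (a) follows. A trigger
comes from two alarms placed as in \eqref{eq-cone}. Each of them is within
$40\ell$ of $K_k\cup E_k$, and (b) follows from \eqref{eq-two}.

Now assume that $B(z,40\ell')$ does not meet $K_{k+1}\cup E_{k+1}$, and let us
apply Proposition \ref{pr-sim}(ii). An alarm of level $k+1$ at $z$ would come
from a trigger within $2\ell'$, contrary to (b). By (a) and \eqref{eq-two}, at
least two of the three probes return white, for any service job anchored within
$4\ell'$ of $z$. So each of these jobs which passes starts a white sample
courier. These couriers have $r'$-separated anchors, so they pass. This proves
the claims on samples.
\end{proof}

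Say that $y$ is \emph{$k$-whitened} if $\xi_k$ has a carrier in $B(y,2L_k)$,
and all its carriers in $B(y,4L_k)$ have a white order. Set
$\sigma_k=\ell_{k_0}+\dots+\ell_k\leq2\ell_k$.

\begin{lemm}\label{le-paint}
If $y$ is $k$-whitened and $d(y,E_k)>30\ell_k$, then $y+\sigma_ke\notin K_k$.
\end{lemm}

\begin{proof}
For $k=k_0$, the background is white within distance $1$ of $y+\ell e$, and we
apply Lemma \ref{le-code}. Let $y$ satisfy the assumptions at level $k+1$, and
set $\tilde y=y+\ell'e$. A service job covers $B(\tilde y,L')$ with white
relayed tokens. A black relayed token in this ball would come from a black
order in $B(y,4L')$. Since relayed tokens have priority, $\tilde y$ is
$k$-whitened. By induction, $\tilde y+\sigma_ke$ is outside $K_k$ or within
$32\ell$ of $E_k$. In both cases it is outside $K_{k+1}$.
\end{proof}

\subsection{Black regions spread slowly and raise alarms}

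Set
\[
s_k=\frac1{100}-\frac1k,\qquad \lambda_k=\frac1{10}+\frac1k,\qquad
m_{k_0}=1,\qquad m_{k+1}=k^7\ell_k .
\]
Observe that $m_k\leq L_k$.

\begin{defi}
A point $z+(x,-\theta)$ with $\theta>0$ is a \emph{right $k$-predecessor} of
$z$ if $x\geq-s_k\theta$, and a \emph{left $k$-predecessor} if
$x\leq s_k\theta$.

A point $z$ is \emph{$k$-free} if $d(z,E_k)>30\ell_k$ and no carrier of $\xi_k$
in $B(z-\ell_ke,4L_k)$ has a black order.

A point $z\in K_k$ is \emph{$k$-exposed} if $x\leq\lambda_k|t|$ for every point
$z+(x,t)$ of $K_k\cap B(z,\ell_k)$.
\end{defi}

By Proposition \ref{pr-sim}(ii),
\begin{equation}\label{eq-free}
\text{if $z$ is $(k+1)$-free, $\xi_k$ has no black relayed token in }B(z,L').
\end{equation}

\begin{prop}\label{pr-PA}
For all $k\geq k_0$, we have:
\begin{itemize}
\item[$(P_k)$] a $k$-free point of $K_k$ has a left and a right $k$-predecessor
in $K_k$, within distance $m_k$;
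\item[$(A_k)$] if $z$ is $k$-exposed and all the points of $B(z,L_k)$ are
$k$-free, then $\xi_k$ has an alarm in $B(z,2\ell_k)$.
\end{itemize}
\end{prop}

\begin{proof}
Consider first $k=k_0$. If $z$ is black and free, then by Lemma \ref{le-code}
the background is black at some cell within $2^{-k_0/2}\leq s_{k_0}$ of $z$.
This is not due to an order, so the color of this cell was black at the
previous time. This gives $(P_{k_0})$. Under the assumptions of $(A_{k_0})$,
step 2 creates an alarm at $z+e$.

Now assume $(P_k)$ and $(A_k)$.

\medskip

\emph{Proof of $(P_{k+1})$.} Let $z\in K_{k+1}$ be $(k+1)$-free. We claim that
\begin{equation}\label{eq-pred}
\parbox{0.82\textwidth}{every $w\in K_k\cap B(z,k^8\ell)$ with
$d(w,E_k)>30\ell$ has a left and a right $k$-predecessor in $K_k\cup E_k$,
within distance $8k\ell$.}
\end{equation}
If $w$ is $k$-free, this follows from $(P_k)$. Otherwise, by \eqref{eq-free},
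$w$ is within $2\ell$ of the rectangle of a painter whose two probes returned a
black letter. Lemma \ref{le-quiet}(a) gives a point of $K_k\cup E_k$ near each
probe, and these are the two predecessors.

If $d(z,E_k)>2k^2\ell$, the predecessors of $z$ given by \eqref{eq-pred} are in
$K_{k+1}$, and we are done. Otherwise, choose $f\in E_k$ with
$k^2\ell<|z-f|\leq2k^2\ell$, and take $f$ as the origin. By
\eqref{eq-cluster}, the only points of $E_k$ that matter are in $B(0,L)$.

From a point $w\in K_k\cap B(0,k^3\ell)$, we follow predecessors by
\eqref{eq-pred}, and stop if we enter $B(0,31\ell)$. This \emph{chain} can be
steered so that each of its points $w+(x,-\theta)$ satisfies
\begin{equation}\label{eq-strip}
-s_k\theta\leq x\leq16k\ell+s_k\theta .
\end{equation}
Indeed, choose the right predecessor when $x+s_k\theta\leq8k\ell$, and the left
one otherwise. There is also a chain satisfying the mirror image of
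\eqref{eq-strip}.

Suppose that some $w\in K_k\cap B(0,k^3\ell)$ has $t(w)<-40\ell$. Its chain
does not enter $B(0,31\ell)$. Let $z+(x,-\theta)$ be its first point with
$\theta\geq k^6\ell$. This point is in $K_{k+1}$, within $m_{k+1}$ of $z$, and
\[
|x|\leq3k^3\ell+s_k\theta\leq s_{k+1}\theta .
\]
So it is both a left and a right $(k+1)$-predecessor of $z$.

It remains to exclude the case where there is no such $w$. In words, the errors
near $f$ then fall in a white region, and we have to show that their island is
repaired before it reaches $z$. In this case, the chains from a point of
$K_k\cap B(0,3k^2\ell)$ must stop in $B(0,31\ell)$. By \eqref{eq-strip} and its
mirror image,
\begin{equation}\label{eq-V}
K_k\cap B(0,3k^2\ell)\ \subset\ V=\{(x,t)\mid t\geq-31\ell,\
|x|\leq32\ell+t/100\}.
\end{equation}
In particular $t(z)>k^2\ell$.

There is no black order of level $k$ in $B(0,50k\ell)$. Indeed, it would come
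from two probes in $B(0,60k\ell)$, at horizontal distance $4k\ell$ and both
within $50\ell$ of $V$, which is too narrow. So the points of
$B(0,40k\ell)\setminus B(0,31\ell)$ are $k$-free. The chain from $z$ has a
point whose time is in $[20k\ell,30k\ell]$. From there, we continue it using
$(P_k)$, with steps of length at most $L$. We obtain:
\begin{equation}\label{eq-persist}
\text{each time of $[32\ell,20k\ell]$ is within $L$ of the time of a point of }
K_k\cap V .
\end{equation}

Let $w$ maximize $x-\lambda_k|t-10^4\ell|$ over $K_k\cap B(0,30k\ell)$. By
\eqref{eq-persist}, the maximum is at least $-134\ell$. On $V$, this function
is at most $132\ell-0.09\,|t-10^4\ell|$. So $|t(w)-10^4\ell|\leq3000\ell$. By
the triangle inequality, $w$ is $k$-exposed. By $(A_k)$, there is an alarm
within $2\ell$ of $w$, and it is isolated by Proposition \ref{pr-sim}(iii).

This alarm is within $O(\ell)$ of the origin, so the probes of its painter are
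at distance more than $k\ell$ from $V$. By \eqref{eq-V} and Lemma
\ref{le-quiet}(a), they return white, and the rectangle is covered with white
paint tokens. Since there is no black order, the points of the rectangle at
distance more than $5L$ from its boundary are $k$-whitened. By Lemma
\ref{le-paint}, $K_k\cap V$ has no point whose time is in
$[10.1\,k\ell,10.9\,k\ell]$. This contradicts \eqref{eq-persist}.

\medskip

\emph{Proof of $(A_{k+1})$.} Let $z$ satisfy the assumptions, and take it as
the origin. We first find a trigger near $z$, and then a pulse whose courier
passes.

Follow right predecessors from $z$, using $(P_{k+1})$. Since $z$ is exposed, we
get points $(x,-\theta)\in K_{k+1}$ with
$-\theta/100\leq x\leq\lambda_{k+1}\theta$, at steps of length at most
$k^7\ell$, until $\theta\geq k^{12}\ell$. For $\tau\in\{k^8\ell,k^{11}\ell\}$,
let $w_\tau=(x,t)$ maximize $x-\lambda_k|t+\tau|$ over
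$K_{k+1}\cap B(0,\ell')$. The points just found show that the maximum is at
least $-\tau/50$. So
\[
\lambda_k|t+\tau|-\tau/50\ \leq\ x\ \leq\ \lambda_{k+1}|t| .
\]
Since $1/10\leq\lambda_k\leq1/8$ and $\lambda_k-\lambda_{k+1}=1/(k(k+1))$, this
implies
\[
-k^2\tau\leq t\leq-\tau/4,\qquad |x|\leq|t|/8 .
\]
Together with $z$, we have three points. For any two of them, the difference of
times is in $[k^8\ell/4,k^{13}\ell]$, and it is at least four times the
horizontal distance. By \eqref{eq-cluster}, two of them are at distance more
than $k^3\ell$ from $E_k$.

Let $w$ be one of these two. The sets $K_k$ and $K_{k+1}$ coincide on
$B(w,\ell)$, so $w$ is $k$-exposed. There is an isolated alarm of level $k$
within $12k\ell$ of $w$. Indeed, if all the points of $B(w,L)$ are $k$-free,
this follows from $(A_k)$ and Proposition \ref{pr-sim}(iii). If not,
\eqref{eq-free} gives a native paint token near $w$, and we take the anchor of
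its painter. Of the two alarms thus found, the later one is in the set
\eqref{eq-cone} of the earlier one. So there is a trigger within $2k^{15}\ell$
of $z$. By Lemma \ref{le-pulse}, there is a pulse $p_0\in B(0,3L')$.

As long as it is possible, choose a pulse $p_{i+1}\succ p_i$ within $r'$ of
$p_i$. Write $p_i=(x_i,t_i)$; the sequence $(x_i)$ is nondecreasing. The
following estimates hold until the first exit from $B(0,30L')$, included. By
Lemma \ref{le-quiet}(b), and since $z$ is exposed,
\[
x_i\leq|t_i|/8+L'.
\]
Cut the sequence each time that $t_i$ has changed by at least $L'/4$ since the
last cut. By Lemma \ref{le-pulse}, $x_i$ increases between two cuts by at least
a third of this change. So
\[
x_i\ \geq\ x_0+\bigl(|t_i-t_0|-L'/4\bigr)/3\ \geq\ |t_i|/3-5L'.
\]
Hence $|t_i|\leq29L'$ and $|x_i|\leq5L'$. The sequence never leaves
$B(0,30L')$, so it is finite. By Lemma \ref{le-jobs}(b), the courier started by
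its last pulse passes. By Proposition \ref{pr-sim}(ii), $\xi_{k+1}$ has an
alarm in $B(0,2\ell')$.
\end{proof}

\subsection{The hierarchy disappears away from the errors}

\begin{proof}[Proof of Proposition \ref{pr-main}]
Suppose that $z\in\bigcap_kK_k$, and choose $k$ with $k^{10}>t(z)+10$. We have
$d(z,E_k)>k^2\ell_k$. By \eqref{eq-past}, the points of $B(z,\ell_k)$ whose
time is at most $t(z)$ are $k$-free. Applying $(P_k)$ at most $t(z)+1$ times,
we stay in this ball and reach a black point at a negative time, which is
absurd. So every point of $K_j$ is within $k^2\ell_k$ of $E_k$, for some
$k\geq j$.

Now assume that $d(z,E_k)>\ell_{k+2}$ for all $k$. By the above,
$d(z,K_k)>\ell_{k+2}/2$ for all $k$. By Lemma \ref{le-quiet},
\begin{equation}\label{eq-noalarm}
\xi_k\text{ has no alarm in }B(z,\ell_{k+2}/3).
\end{equation}
Suppose that $X(z)\neq\omega$. Let us show that each $\xi_k$ has a carrier
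$z_k\in B(z,30\ell_k)$ with $t(z_k)\leq t(z)+L_k$. The letter $X(z)$ is due to
a mark or to an order. So a carrier or a sample is stored near $z$, and a
sample comes from an earlier carrier. This gives $z_{k_0}$.

The carrier $z_k$ has a deadline or lists a token. A deadline, a small job, an
alarm courier or an alarm transmitter would go back to an alarm of level $k$
within $O(\ell')$, contrary to \eqref{eq-noalarm}. So $z_k$ lists a token of an
update job, a service job, a sample courier or a sample transmitter. By
Proposition \ref{pr-sim}(ii), each of these goes back to a carrier or an alarm
of level $k+1$, earlier than the token and within $20\ell'$. By
\eqref{eq-noalarm} it is a carrier, and we call it $z_{k+1}$.

Finally, $z_k$ is a candidate, so $\xi_k$ has an event at a time at most
$t(z)+L_k-\ell_k$. For large $k$, this contradicts \eqref{eq-past}.
\end{proof}

\section{Consequences for PCA}

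\subsection{Invariant measures}

Say that a PCA, of any neighborhood, is \emph{$\varepsilon$-close} to $\Phi$ if
each cell always takes the letter given by $\Phi$ with probability at least
$1-\varepsilon$. Such a PCA may have positive rates, and its errors may be
biased in any way.

\begin{cor}
A PCA which is $\varepsilon$-close to $\Phi$ has, for each $\omega\in\A$, a
shift-invariant invariant measure $\mu_\omega$ with
$\mu_\omega(x_0\neq\omega)\leq C\varepsilon$. If $C\varepsilon<1/2$, these
measures are distinct, and the PCA is not ergodic.
\end{cor}

\begin{proof}
The space-time diagram started from $\omega^\Z$ is an
$\varepsilon$-perturbation. Take an accumulation point of the Ces\`aro means of
the laws of its rows, and apply Theorem \ref{th-main}.
\end{proof}

On the alphabet $\{0,1\}$, the same argument applies when the initial measure
is the Bernoulli product measure of parameter $p$, with $\varepsilon$ replaced
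by $\max(\varepsilon,\min(p,1-p))$. So, for $p$ close to $0$ or $1$, the
majority letter is remembered forever in spite of the noise. Without noise,
such measures are classified by any rule which erases islands in linear time
\cite{taati}.

\subsection{Neighborhood of size 2}

\begin{cor}\label{co-two}
On some finite alphabet, there is a CA of neighborhood $\{0,1\}$ with two
stable constant configurations.
\end{cor}

\begin{proof}
Take $\A=\{0,1\}$, and let $\{-R,\dots,R\}$ be a neighborhood of $\Phi$.
Composing $\Phi$ with a shift only shears the diagrams, and gives the
neighborhood $\{0,\dots,2R\}$. Grouping the cells in blocks of length $2R$, we
obtain a CA of neighborhood $\{0,1\}$. An $\varepsilon$-perturbation for this
CA is an $\varepsilon^{1/(2R)}$-perturbation for the original cells. So the
constant configurations made of the blocks $0^{2R}$ and $1^{2R}$ are stable.
\end{proof}

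\section{Related open issues}

Theorem \ref{th-main} gives an alphabet of size 2, and Corollary \ref{co-two} a
neighborhood of size 2. In each case the other parameter is enormous. The
construction says nothing about the PCA for which both have size 2, and it
remains open whether positive rates imply ergodicity in that family.

Three features of Toom's rule are not established here. Our automaton does not
commute with the exchange of $0$ and $1$. We bound its erosion time by
$N^{1+o(1)}$, and not by $O(N)$. And the proof uses exact time differences, so
it does not apply to continuous-time updating. We also do not know whether the
measures $\mu_\omega$ generate all the shift-invariant invariant measures of a
small positive perturbation.

\end{document}
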